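\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

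\begin{document}

\title[Alexander polynomials of plane curves]
{Alexander polynomials of plane curves:\\ Multiplicities and invariant webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the roots of the Alexander polynomial of an irreducible plane curve with weighted homogeneous singularities have multiplicities bounded by an absolute constant. No bound is assumed on the degree of the curve or on the multiplicities of its singular points. The main step holds for arbitrary singularities: an irreducible curve of degree $n$ with a root of large multiplicity $k$ is a leaf of a web with at most six sheets and of degree $O(n/k)$. The web comes from differential equations satisfied by the abelian integrals of the associated cyclic multiple plane.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Multiplicities and characteristic varieties}
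Let $C\subset\PP^2$ be an irreducible complex curve of degree $n$. Let $G$ be the fundamental group of the complement of $C$ and a general line. Then $b_1(G)=1$, and the Alexander polynomial $\Delta_C(t)$ of $G$ is a product of cyclotomic polynomials \cite{Li}.

Dimca, Papadima and Suciu \cite{DPS} showed that the multiplicities of the factors of an Alexander polynomial bound the twisted Betti numbers of the group. For our group $G$ the monodromy is semisimple, and their bounds are equalities. Thus a character $\lambda\ne1$ lies in the $k$-th characteristic variety of $G$ exactly when it is a root of $\Delta_C$ of multiplicity at least $k$.

How large can these multiplicities be? The question goes back to Zariski's work on irregular cyclic multiple planes \cite{Za}. Restriction to a line gives the bound $n-2$. For curves with nodes and cusps, better bounds, still linear in $n$, are due to Cogolludo and Libgober \cite{CL} and to Kloosterman \cite{Kl}. Examples are much smaller: the curve of degree $12$ with $39$ cusps in \cite{CL} has a root of multiplicity $4$.

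\subsection{An absolute bound}
Write $\mu(C)$ and $\tau(C)$ for the sums of the Milnor and Tjurina numbers of the singular points of $C$. They are equal when all the singularities are weighted homogeneous.

\begin{thm}\label{thmA}
Let $C$ be an irreducible plane curve of degree $n$, and let $k$ be the multiplicity of a root of $\Delta_C$.
\begin{enumerate}
\item If all singularities of $C$ are weighted homogeneous, then $k\le 16794$.
\item For arbitrary singularities, if $k>126$, then
\[
\mu(C)\ge\Big(1-\frac{2315}{k-126}\Big)n^2
\qquad\text{and}\qquad
\tau(C)\le\frac{31}{36}(n-1)^2 .
\]
\end{enumerate}
\end{thm}

Part (1) allows singular points whose local Alexander polynomials have roots of arbitrarily large multiplicity. Part (2) also gives an absolute bound, $k\le166806$, for every irreducible curve with $\mu(C)-\tau(C)\le n^2/8$. For comparison, every reduced curve satisfies $\mu(C)-\tau(C)<n^2/4$, by Almir\'on's theorem \cite{Al}. An application to Mordell--Weil ranks is given in Corollary \ref{cor:mw}.

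\subsection{Invariant webs}
A web with $c$ sheets assigns $c$ tangent directions, algebraically, to a general point of the plane. Its degree is the number of its tangencies with a general line. A curve is invariant if its tangent direction is always one of those of the web; see Definition \ref{def:web}. Theorem \ref{thmA} rests on the following result.

\begin{thm}\label{thmB}
Let $C$ be an irreducible plane curve of degree $n$, with arbitrary singularities. Suppose $\Delta_C$ has a root of multiplicity $k\ge234$. Then $C$ is invariant under an irreducible web with $c$ sheets and of degree $d$, where
\[
2\le c\le6,\qquad d\le\frac{18\,n}{k-126}.
\]
\end{thm}

\subsection{Jets of abelian integrals}
The roots of $\Delta_C$ are accounted for by holomorphic $1$-forms on cyclic covers of the plane. The primitives of such a form are multivalued functions on $\PP^2\setminus C$. Up to a constant, they look like $y^a g(x,y)$ near a smooth point of $C=\{y=0\}$, with $g$ holomorphic and $0<a<1$. We call $a$ the \emph{exponent} of the form.

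The space of $j$-jets in two variables has dimension $\binom{j+2}{2}$. The primitives fill only a small part of it, however many of them there are.

\begin{thm}\label{thmC}
Let $C$ be a reduced plane curve. At a general point of $\PP^2$, the $j$-jets of the primitives of the holomorphic $1$-forms of exponent $a$ span a space of dimension at most $1+j/a$.
\end{thm}

So the primitives satisfy common linear partial differential equations of bounded order. The web of Theorem \ref{thmB} is a common factor of the symbols of such equations.

\subsection{Sources, and what remains open}
The link between Alexander polynomials, Albanese varieties and pencils in \S\ref{sec:forms} is standard; see \cite{Li,ACL}. The degree count in \S\ref{sec:jets} is in the tradition of the Wronskian arguments of \cite{SV} and \cite{Pe}. In \S\ref{sec:milnor} we use the fact that the class of $i\,\omega\wedge\bar\omega$ has square zero and is orthogonal to the branch curve. Xie, Yu and Zheng \cite{XYZ} use this fact for line arrangements. We average it over all forms $\omega$, in the manner of Welch's bound \cite{We}. The relation between monodromy and Jacobian syzygies in \S\ref{sec:tjurina} is familiar from the work of Dimca and Sticlaru \cite{DS}.

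We do not prove that the multiplicities are bounded for all irreducible curves. Our results show that curves with unbounded multiplicities would be leaves of webs of degree $o(n)$, with $\mu=(1-o(1))n^2$ and $\mu-\tau\ge(5/36-o(1))n^2$. We cannot rule out such curves. The numerical constants are presumably far from optimal.

\section{Cyclic covers and holomorphic forms}\label{sec:forms}

\subsection{Exponents}
Let $C=\{f=0\}$ be a reduced curve of degree $n$, and let $N\ge2$ divide $n$. Let $X\to\PP^2$ be the minimal sequence of point blow-ups after which the strict transform $\tilde C$ is smooth and the total transform has normal crossings.

Let $\bar Y$ be the normalization of $X$ in the function field of the cover $w^N=f$. It has only cyclic quotient singularities. Let $Y$ be its minimal resolution, with projection $\pi\colon Y\to X$. The group $\Gamma$ of $N$-th roots of unity acts on $Y$.

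For $a=\ell/N$ with $0<\ell<N$ and $\gcd(\ell,N)=1$, let $H_a\subset H^0(Y,\Omega^1_Y)$ be the subspace on which $\Gamma$ acts as it does on $w^\ell$. We use the following known facts; see \cite{Li} and \cite{DP}. The roots of $\Delta_C$ are $n$-th roots of unity. The multiplicity $k$ of a root of order $N\ge 2$ is the dimension of the eigenspace of $H^1(Y,\C)$ for any faithful character of $\Gamma$. Hence, for every $a$ as above,
\begin{equation}\label{eq:hodge}
k=\dim H_a+\dim H_{1-a}.
\end{equation}

Above a smooth point of $C$, the surface $Y$ has coordinates $(x,w)$, where $y=w^N$ is a local equation of $C$. A form $\omega\in H_a$ is closed, so it has a local primitive that transforms like $w^\ell$. Therefore
\begin{equation}\label{eq:local}
\omega=d\big(y^a g(x,y)\big),\qquad g\text{ holomorphic}.
\end{equation}

\begin{lemma}\label{lem:wedge}
If $\omega\in H_a$, $\eta\in H_b$ and $a+b\ge1$, then $\omega\wedge\eta=0$.
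\end{lemma}

\begin{proof}
The tensor $(\omega\wedge\eta)^{\otimes N}$ is invariant, so it descends to $\PP^2\setminus C$. By \eqref{eq:local}, the form $\omega\wedge\eta$ is a holomorphic multiple of $y^{a+b-1}dx\wedge dy$ near a smooth point of $C$. We obtain a pluricanonical form on $\PP^2$ that is regular off a finite set. Such a form is zero.
\end{proof}

\subsection{Irreducible curves}

\begin{prop}\label{prop:forms}
Let $C$ be irreducible. Suppose $\Delta_C$ has a root of order $N$ and multiplicity $k\ge3$. Then there is an exponent $a$ with $1/6\le a<1/2$ such that $\dim H_a=k$, and $H_a$ contains two forms with non-zero wedge product.
\end{prop}

\begin{proof}
Since $C$ is irreducible, $1$ is not a root, so $N\ge2$. Fix an exponent $a\le1/2$. We claim that the wedge product does not vanish identically on $W=H_a+H_{1-a}$.

Suppose it does. We have $\dim W\ge2$ by \eqref{eq:hodge}. The Castelnuovo--de Franchis theorem gives a map with connected fibers from $Y$ to a curve $S$, from which $W$ is pulled back. This map is determined by $W$, so $\Gamma$ acts on $S$. The action is faithful, because it is faithful on $W$. The quotient $S/\Gamma$ is dominated by $\PP^2$, so it is $\PP^1$. We obtain a pencil $\PP^2\dashrightarrow\PP^1$, and $\C(Y)$ is the compositum of $\C(\PP^2)$ and $\C(S)$.

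Let $s$ be the number of branch points of $S\to\PP^1$. A faithful character occurs $s-2$ times in $H^1(S,\C)$, so $k\le s-2$. The cover $Y\to\PP^2$ is unramified off $C$. Hence, in the member of the pencil over a branch point of index $e$, every component other than $C$ has multiplicity divisible by $e$.

The curve $C$ lies in at most one member. So at least $s-1$ members have only multiple components. Let $d$ be the degree of the pencil. The Riemann--Hurwitz formula on a general line gives $(s-1)d/2\le2d-2$. Thus $s\le4$ and $k\le2$. This contradiction proves the claim.

The claim and Lemma \ref{lem:wedge} exclude $N=2$. For $N\geq 3$, take
\[
a=\tfrac12-\tfrac1{2N},\qquad a=\tfrac12-\tfrac1N,\qquad\text{or}\qquad a=\tfrac12-\tfrac2N,
\]
according as $N$ is odd, divisible by $4$, or congruent to $2$ modulo $4$. Then $a$ has denominator $N$, and $1/6\le a<1/2$. By Lemma \ref{lem:wedge}, a non-zero form in $H_{1-a}$ would be pointwise proportional to every form in $W$, contrary to the claim. So $W=H_a$, and \eqref{eq:hodge} finishes the proof.
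\end{proof}

\section{Differential equations for abelian integrals}\label{sec:jets}

In this section $C$ is any reduced curve, and $\omega_1,\dots,\omega_k$ are linearly independent forms in $H_a$. We write $T$ for the tangent sheaf of $\PP^2$. The degree of a coherent sheaf on $\PP^2$ is the degree of its first Chern class, so torsion along a curve contributes to it.

\subsection{The annihilator}\label{ss:ann}
Put $\cL=\OO(-an)$. A lifting to $Y$ of a simply connected open subset of $\PP^2\setminus C$ determines a section $f^a=w^\ell$ of $\cL^{-1}$, as well as branches of the $\omega_i$. Another lifting multiplies all of them by the same root of unity. Choose primitives $u_i$ of the $\omega_i$, and consider the local sections
\[
g_0=f^{-a},\qquad g_i=f^{-a}u_i\quad(1\le i\le k)
\]
of $\cL$. They are linearly independent over $\C$, and they have the following two properties.
\begin{enumerate}
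\item[(i)] The section $g_0$ is determined up to a constant factor. For $i\ge1$, the section $g_i$ is determined up to adding a constant multiple of $g_0$.
\item[(ii)] Near a smooth point of $C$, the sections $g_1,\dots,g_k$ can be chosen to extend holomorphically across $C$. This is \eqref{eq:local}.
\end{enumerate}

Let $\cD_j$ be the sheaf of differential operators $\cL\to\cL$ of order at most $j$, viewed as a left $\OO$-module. It is locally free, and $\cD_j/\cD_{j-1}=\Sym^jT$. Let $\cA_j$ be the kernel of the $\OO$-linear map
\[
\cD_j\longrightarrow\OO(jC),\qquad P\longmapsto P(g_0)/g_0 .
\]

Let $P$ be a local section of $\cA_j$, and let $i\ge1$. By (i), the section $P(g_i)$ does not depend on any choice. By (ii), it is holomorphic at the smooth points of $C$. By Hartogs' theorem, it is holomorphic at the singular points too. So there is an $\OO$-linear map, algebraic by GAGA,
\begin{equation}\label{eq:beta}
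\cA_j\longrightarrow\cL^{\oplus k},\qquad P\longmapsto\big(P(g_1),\dots,P(g_k)\big).
\end{equation}

Let $\cN_j$ be its kernel. It consists of the operators that kill all of $g_0,\dots,g_k$. Put $\cQ_j=\cD_j/\cN_j$ and $r_j=\rank\cQ_j$. Then $r_j$ is the dimension of the span of the $j$-jets of $g_0,\dots,g_k$ at a general point. This is also the dimension of the span of the $j$-jets of $1,u_1,\dots,u_k$. In particular, $r_j=k+1$ for large $j$.

\subsection{The basic inequality}
Let $\cS_i\subset\Sym^iT$ be the sheaf of symbols of the operators in $\cN_i$. Put
\[
\cG_i=\cQ_i/\cQ_{i-1}=\Sym^iT/\cS_i,\qquad h_i=\rank\cG_i .
\]
Since $\cQ_0=\OO$, we have $r_j=1+h_1+\dots+h_j$ and $\sum_{i\ge1}h_i=k$. Each $\cG_i$ is globally generated, so $\deg\cG_i\ge0$.

\begin{prop}\label{prop:basic}
For every $j\ge1$,
\begin{equation}\label{eq:basic}
\sum_{i=1}^j\Big(a\,h_i+\frac{\deg\cG_i}{n}\Big)\le j .
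\end{equation}
\end{prop}

\begin{proof}
The sheaf $\cQ_j$ is an extension of $\cD_j/\cA_j$ by $\cA_j/\cN_j$. The first is a non-zero subsheaf of $\OO(jC)$, so it has rank $1$ and degree at most $jn$. The second has rank $r_j-1$ and embeds in $\cL^{\oplus k}$, so it has degree at most $-an(r_j-1)$. Hence
\[
\sum_{i=1}^j\deg\cG_i=\deg\cQ_j\le jn-an(h_1+\dots+h_j).\qedhere
\]
\end{proof}

Dropping the terms $\deg\cG_i$ from \eqref{eq:basic} gives $r_j\le1+j/a$. This proves Theorem \ref{thmC}.

We view sections of $\Sym^iT$ as polynomial functions on cotangent vectors.

\begin{lemma}\label{lem:symbol}
For $i\ge1$, every local section $s$ of $\cS_i$ satisfies $s(df)=0$ along $C$.
\end{lemma}

\begin{proof}
Let $P\in\cN_i$ have symbol $s$. In a local trivialization,
\[
0=f^{a+i}P(f^{-a})\equiv(-a)(-a-1)\cdots(-a-i+1)\,s(df)\pmod f .
\]
The numerical factor is not zero.
\end{proof}

\section{Invariant webs}\label{sec:webs}

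\subsection{Webs and their discriminants}
We refer to \cite{PP} for background on webs.

\begin{definition}\label{def:web}
A \emph{web} with $c\ge1$ sheets and of degree $d$ is a section $\sigma$ of $\Sym^cT\otimes\OO(d-c)$ that vanishes at only finitely many points. The curve $C$ is \emph{invariant} under $\sigma$ if $\sigma(df)=0$ along $C$.
\end{definition}

A web defines a divisor of bidegree $(d,c)$ in the flag variety of points and lines of $\PP^2$. All components of this divisor dominate $\PP^2$. We call the web \emph{irreducible} if the divisor is reduced and irreducible. Effective divisors on the flag variety have non-negative bidegrees. So an irreducible curve that is invariant under $\sigma$ is invariant under an irreducible web with at most $c$ sheets and of degree at most $d$.

Let $\sigma$ be irreducible, with $c\ge2$. Its discriminant is a non-zero section of $(\det T)^{c(c-1)}\otimes\OO\big((2c-2)(d-c)\big)$. It defines a curve $D$ with
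\begin{equation}\label{eq:disc}
\deg D=(c-1)(2d+c).
\end{equation}
Near a point $p\notin D$, the web is a product of $c$ pairwise independent vector fields. Each branch of an invariant curve at $p$ is an integral curve of one of them. Hence an invariant curve has at most $c$ branches at $p$, and they are smooth and pairwise transverse.

\subsection{Webs with one sheet}
Let $r(C)$ be the least $r$ for which some non-zero vector field $v=\sum v_i\,\partial/\partial x_i$ on $\C^3$, with coefficients homogeneous of degree $r$, satisfies $v(f)=0$.

\begin{lemma}\label{lem:mdr}
If $H_a$ contains two forms with non-zero wedge product, then $r(C)>an$. In that case $C$ is not invariant under a web with one sheet and of degree at most $an$.
\end{lemma}

\begin{proof}
Local sections of $\cL$ are homogeneous functions of degree $-an$ on $\C^3$. So a field $v$ as above is a global section of $\cA_1\otimes\OO(r-1)$. Its image under \eqref{eq:beta} lies in $H^0(\OO(r-1-an))^{\oplus k}$. If $r\le an$ this space is zero, so $v(u)=0$ for every primitive $u$ of a form in $H_a$.

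Since $v(f)=0$, the field $v$ is not a multiple of the Euler field. It therefore defines a direction at a general point of $\PP^2$. All forms in $H_a$ vanish on that direction, so their wedge products vanish. This contradicts the hypothesis.

A web with one sheet and of degree $d$ is represented by a homogeneous field $v$ of degree $d$ that is not a multiple of the Euler field. If $C$ is invariant, then $f$ divides $v(f)$. Subtracting a multiple of the Euler field gives $v(f)=0$, so $d\ge r(C)$.
\end{proof}

\subsection{Common factors of symbols}
Let $K=\C(\PP^2)$, and identify the generic fiber of $\bigoplus_i\Sym^iT$ with $S=K[\xi,\eta]$. Let $J_i\subset S_i$ be the generic fiber of $\cS_i$, so that $h_i=i+1-\dim J_i$. The annihilator of $g_0,\dots,g_k$ is a left ideal, so $\bigoplus J_i$ is an ideal of $S$. We need the following case of Macaulay's growth theorem.

\begin{lemma}\label{lem:mac}
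Let $W\subset S_i$ be a non-zero subspace, of codimension $c$. Then $\dim S_1W\ge\dim W+1$. If equality holds, then $W=\sigma S_{i-c}$ for some $\sigma\in S_c$.
\end{lemma}

\begin{proof}
We have $\xi W\ne\eta W$, as one sees from the largest power of $\xi$ dividing all the elements of either space. This gives the inequality.

Put $W'=\{p\in S_{i-1}:\xi p,\eta p\in W\}$, so that $\xi W\cap\eta W=\xi\eta W'$. Equality means $\dim W'=\dim W-1$. If $\dim W=1$ there is nothing to prove. Otherwise, the inequality for $W'$ forces $S_1W'=W$, and we conclude by induction on $\dim W$.
\end{proof}

Thus $h_i=i+1$ as long as $J_i=0$. From the first $i$ with $J_i\ne0$ on, the sequence $h_i$ does not increase. For $c\ge1$, consider the interval of integers
\[
I_c=\{i: J_i\ne0,\ h_i=c\},\qquad L_c=|I_c| .
\]
Its elements are at least $c$. If $L_c\ge2$, Lemma \ref{lem:mac} gives one form $\sigma_c\in S_c$ with $J_i=\sigma_cS_{i-c}$ for all $i\in I_c$. After clearing denominators and common factors, $\sigma_c$ becomes a web with $c$ sheets. Let $d_c$ be its degree.

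\begin{lemma}\label{lem:degree}
Let $C$ be irreducible, let $L_c\ge2$, and let $i\in I_c$. Then $\deg\cG_i\ge(i-c+1)d_c$. If $C$ is not invariant under $\sigma_c$, then $\deg\cG_i\ge n$.
\end{lemma}

\begin{proof}
Let $\bar\cS_i\subset\Sym^iT$ be the image of $\Sym^{i-c}T\otimes\OO(c-d_c)$ under multiplication by $\sigma_c$. By Gauss's lemma, $\cS_i\subset\bar\cS_i$, and the quotient is a torsion sheaf. Since $\deg\Sym^iT=3i(i+1)/2$, we have
\begin{equation}\label{eq:degG}
\deg\cG_i=(i-c+1)d_c+\frac{c\,(4i-c+1)}{2}+\deg(\bar\cS_i/\cS_i).
\end{equation}
All three terms are non-negative, which proves the first assertion.

Suppose $C$ is not invariant. Near a general point of $C$, take a vector field $v$ transverse to $C$. The section $\sigma_cv^{i-c}$ of $\bar\cS_i$ does not vanish on $df$ along $C$. By Lemma \ref{lem:symbol}, it is not a section of $\cS_i$. So the support of $\bar\cS_i/\cS_i$ contains $C$, and the last term in \eqref{eq:degG} is at least $n$.
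\end{proof}

\begin{example}
The inequality \eqref{eq:basic} can be an equality. Let $C$ be the union of $N$ general members of a general pencil of degree $e$. The base of the pencil provides $k=(1-a)N-1$ forms of exponent $a$. For these forms $h_1=\dots=h_k=1$, and the symbols are the multiples of the foliation defined by the pencil, which has degree $2e-2$. The computation \eqref{eq:degG} gives $\deg\cG_i\ge2ei$. So for $j=k$ the left side of \eqref{eq:basic} is at least $ak+k(k+1)/N=k$.
\end{example}

\subsection{Proof of Theorem \ref{thmB}}
Choose $a\ge1/6$ as in Proposition \ref{prop:forms}, and apply \S\ref{sec:jets} to a basis of $H_a$.

Call an index $i\ge1$ with $h_i>0$ \emph{regular} if it lies in an interval $I_c$ with $c\le6$ and $L_c\ge2$. At most $21$ indices with $h_i>0$ are not regular. They are of three kinds.
\begin{itemize}
\item At most $5$ indices have $J_i=0$ and $h_i\le6$.
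\item At most $6$ indices lie in an interval $I_c$ with $c\le6$ and $L_c=1$.
\item At most $10$ indices have $h_i\ge7$. Indeed, if there are any, then $h_i=i+1$ for $i\le6$, and these indices form an interval $[6,j]$. By \eqref{eq:basic} we have $\sum_{i=1}^j(h_i-6)\le0$. The first five terms add up to $-10$, so $j-5\le10$.
\end{itemize}

Now apply \eqref{eq:basic} to the largest $j$ with $h_j>0$. The indices with $h_i>0$ are $1,\dots,j$, and $h_1+\dots+h_j=k$. Hence
\[
\frac k6-21\le\sum_{\substack{c\le6\\ L_c\ge2}}\Big(L_c-\frac1n\sum_{i\in I_c}\deg\cG_i\Big).
\]
For some $c$, the summand is at least $(k-126)/36$, which is positive. By Lemma \ref{lem:degree}, the curve $C$ is invariant under $\sigma_c$, and
\[
\frac{k-126}{36}\le L_c-\frac{L_c^2\,d_c}{2n}.
\]
If $d_c>0$, the right side is at most $n/(2d_c)$. So in all cases $d_c\le18n/(k-126)$.

Pass to an irreducible factor of $\sigma_c$ under which $C$ is invariant. Since $k\ge234$, its degree is at most $n/6\le an$. By Lemma \ref{lem:mdr}, it has at least two sheets. \qed

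\section{Multiplicities and Milnor numbers}\label{sec:milnor}

In this section $C$ is irreducible, $k\ge3$, and $H=H_a$ is the $k$-dimensional space given by Proposition \ref{prop:forms}. The letter $q$ ranges over the points blown up in $X\to\PP^2$, including the infinitely near ones. We write $m_q$ for the multiplicity at $q$ of the strict transform of $C$. We write $E_q\subset X$ for the strict transform of the exceptional curve of $q$, and $\cE_q$ for its total transform. The class of a line is $L$.

\subsection{An averaged intersection inequality}
For $\omega\in H$, the class of $i\,\omega\wedge\bar\omega$ is $\Gamma$-invariant. It is orthogonal to the exceptional curves of $Y\to\bar Y$, because these are rational. Hence it equals $\pi^*\Theta_\omega$ for a class $\Theta_\omega\in H^2(X,\R)$. We have $\Theta_\omega^2=0$, since $\omega\wedge\omega=0$. We also have $\Theta_\omega\cdot\tilde C=0$, by \eqref{eq:local}.

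For an effective divisor $E$ on $X$, the function
\[
\omega\longmapsto\Theta_\omega\cdot E=\frac1N\int_{\pi^*E}i\,\omega\wedge\bar\omega
\]
is a positive semidefinite Hermitian form on $H$. For $E=L$ it is definite, and we denote it by $\|\omega\|^2$. For $E=\cE_q$ we denote it by $\theta_q(\omega)$, and its rank by $\rho_q$.

\begin{prop}\label{prop:average}
With this notation,
\[
\frac{k}{k+1}\,n^2\le\sum_q\frac{\rho_q}{\rho_q+1}\,m_q^2 .
\]
\end{prop}

\begin{proof}
The classes $L$ and $\cE_q$ form an orthogonal basis of $H^2(X,\R)$. In this basis,
\[
\Theta_\omega=\|\omega\|^2L-\sum_q\theta_q(\omega)\cE_q,\qquad
\tilde C=nL-\sum_q m_q\cE_q .
\]
So every unit vector $\omega$ satisfies
\[
\sum_q\theta_q(\omega)^2=1,\qquad\sum_qm_q\theta_q(\omega)=n .
\]

Regard $\theta_q$ as a Hermitian operator, and put $t_q=\tr(\theta_q)/k$. On the unit sphere of $H$, the mean of $\theta_q(\omega)$ is $t_q$. The mean of $\theta_q(\omega)^2$ is
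\[
\frac{(\tr\theta_q)^2+\tr(\theta_q^2)}{k(k+1)}.
\]
If $\rho_q>0$, then $\tr(\theta_q^2)\ge(\tr\theta_q)^2/\rho_q$. Averaging the two identities gives
\[
\sum_{\rho_q>0}\frac{\rho_q+1}{\rho_q}\,t_q^2\le\frac{k+1}{k},\qquad
\sum_{\rho_q>0}m_qt_q=n .
\]
The result follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Local ranks}
Let $E\subset X$ be an exceptional curve or a general line. Suppose it meets the other components of the total transform of $C$ in $v$ points. The normalization of the curves in $Y$ dominating $E$ is a possibly disconnected cyclic cover of $E\cong\PP^1$, branched at no more than $v$ points. Each character of $\Gamma$ occurs at most $\max(v-2,0)$ times in its first cohomology. So the form $\Theta_\omega\cdot E$ has rank at most $\max(v-2,0)$.

For a line, this gives
\begin{equation}\label{eq:line}
k\le n-2 .
\end{equation}
For $E=E_q$, write $v=v_q$. Then
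\[
\rho_q\le R(q):=\sum_{q'}\max(v_{q'}-2,0),
\]
where $q'$ ranges over $q$ and the blown-up points infinitely near to $q$.

For a singular point $p$ of $C$, let $b_p$ be its number of branches and $\delta_p$ its delta invariant. Let $\Lambda_p$ be the part of the sum in Proposition \ref{prop:average} that comes from $p$ and the points infinitely near to it. We use the classical formulas
\[
2\delta_p=\sum_{q\text{ over }p}m_q(m_q-1)=\mu_p+b_p-1 .
\]

\begin{lemma}\label{lem:localrank}
Every singular point satisfies $\Lambda_p\le2\delta_p+2m_p$. If its branches are smooth and pairwise transverse, then $\Lambda_p\le2\delta_p-1$.
\end{lemma}

\begin{proof}
In the second case there is one blow-up, and $\rho_p\le m_p-2$. Hence
\[
\Lambda_p\le\frac{m_p^2(m_p-2)}{m_p-1}=m_p(m_p-1)-\frac{m_p}{m_p-1}\le2\delta_p-1 .
\]

For the general case, let $e_q\in\{0,1,2\}$ be the number of earlier exceptional curves through $q$. The point $q$ is \emph{free} if $e_q=1$, and a \emph{satellite} if $e_q=2$. The \emph{children} of $q$ are the points where the strict transform of $C$ meets the exceptional curve of $q$, right after $q$ is blown up. For a child $q'$, let $\iota(q')$ be the intersection number of these two curves at $q'$. Then $m_{q'}\le\iota(q')$, and the numbers $\iota(q')$ add up to $m_q$. Put $R(q')=0$ if $q'$ is not blown up.

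We claim that $R(q)\le\iota(q)-1$ for free points, and $R(q)\le\iota(q)$ for satellites. A child that is not blown up is free and has $\iota=1$, so the claim holds for it. Now let $q$ be blown up, with $t$ free children, and assume the claim for all its children. Then $v_q=t+e_q$, and
\[
R(q)\le\max(t+e_q-2,0)+m_q-t .
\]
There are three cases.
\begin{enumerate}
\item[(a)] If $e_q\le1$ and $t\ge1$, then $R(q)\le m_q-1$. This includes $q=p$.
\item[(b)] If $e_q=2$, then $R(q)\le m_q$.
\item[(c)] If $e_q=1$ and $t=0$, then $R(q)\le m_q$. Here all branches at $q$ are tangent to the exceptional curve through $q$, so $m_q\le\iota(q)-1$.
\end{enumerate}
This proves the claim by induction, along with the bounds in (a)--(c).

A point of type (a) contributes at most $m_q(m_q-1)$ to $\Lambda_p$. A point of type (b) or (c) contributes at most $m_q^3/(m_q+1)$, which is less than $m_q(m_q-1)+1$. A point of type (c) has a satellite child. So $\Lambda_p-2\delta_p$ is at most twice the number of satellites over $p$.

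It remains to count the satellites. The proximity equality says that $m_q$ is the sum of the multiplicities of the later points lying on the exceptional curve of $q$. Adding these equalities over all $q$ over $p$ gives
\[
\sum_qm_q=\sum_{q\ne p}e_qm_q+b_p .
\]
Hence the multiplicities of the satellites add up to $m_p-b_p$. In particular, there are at most $m_p$ satellites.
\end{proof}

\subsection{The total Milnor number}
The error term $2m_p$ in Lemma \ref{lem:localrank} is controlled by the web of Theorem \ref{thmB}.

\begin{prop}\label{prop:milnor}
If $k>126$, then $n^2-\mu(C)\le2315\,n^2/(k-126)$.
\end{prop}

\begin{proof}
Put $\kappa=k-126$. We may assume $\kappa>2315$, since otherwise there is nothing to prove. Take the web given by Theorem \ref{thmB}, with discriminant curve $D$. By \eqref{eq:line} we have $n>\kappa$. So \eqref{eq:disc} gives
\[
\deg D\le10d+30\le210\,n/\kappa<n .
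\]
Thus $C$ is not a component of $D$. Let $M$ be the sum of the multiplicities of the singular points of $C$ that lie on $D$. By B\'ezout's theorem, $M\le210\,n^2/\kappa$.

Let $\nu$ be the number of singular points of $C$ off $D$. Each of them has at most six branches, which are smooth and pairwise transverse. Put $\gamma=n^2-\sum_p2\delta_p$. The genus formula gives $\gamma\ge0$. Proposition \ref{prop:average} and Lemma \ref{lem:localrank} give
\[
\gamma+\nu\le\frac{n^2}{k+1}+2M .
\]
Therefore
\[
n^2-\mu(C)=\gamma+\sum_p(b_p-1)\le\gamma+5\nu+M
\le\frac{5n^2}{k+1}+11M\le\frac{2315\,n^2}{\kappa}.\qedhere
\]
\end{proof}

\section{Tjurina numbers and the absolute bound}\label{sec:tjurina}

\subsection{The du Plessis--Wall inequality}
Lemma \ref{lem:mdr} says that $f$ has no Jacobian syzygy of small degree. The following theorem turns this into a bound on $\tau(C)$.

\begin{theorem}[du Plessis--Wall \cite{dPW}]\label{thm:dpw}
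Let $C$ be a reduced plane curve of degree $n$, and put $r=r(C)$. Then
\[
\tau(C)\le(n-1)^2-r(n-1-r).
\]
If $2r\ge n$, the right side can be decreased by $\binom{2r+2-n}{2}$.
\end{theorem}

\begin{corollary}\label{cor:tau}
If $C$ is irreducible and $\Delta_C$ has a root of multiplicity at least $3$, then $\tau(C)\le\frac{31}{36}(n-1)^2$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:forms} and Lemma \ref{lem:mdr} give $r>n/6$. If $2r\le n-1$, then $r(n-1-r)\ge\frac5{36}(n-1)^2$, and we are done. Otherwise, write $r=(n-1)/2+x$ with $x>0$. The second part of Theorem \ref{thm:dpw} gives
\[
\tau(C)\le\tfrac34(n-1)^2+x^2-x(2x+1)\le\tfrac34(n-1)^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Part (2) is Proposition \ref{prop:milnor} together with Corollary \ref{cor:tau}. Subtracting the two inequalities, we find that, for $k>126$,
\[
\frac5{36}-\frac{\mu(C)-\tau(C)}{n^2}\le\frac{2315}{k-126}.
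\]
If all singularities are weighted homogeneous, then $\mu(C)=\tau(C)$. Hence
\[
k\le126+2315\cdot\tfrac{36}{5}=16794,
\]
which is Part (1). In the same way, $\mu(C)-\tau(C)\le n^2/8$ gives $k\le126+2315\cdot72=166806$. \qed

\subsection{Mordell--Weil ranks}
The connection between the following elliptic curves and Alexander polynomials is due to Cogolludo and Libgober \cite{CL}.

\begin{corollary}\label{cor:mw}
Let $f(u,v)$ be an irreducible polynomial of degree divisible by $6$. Suppose the projective closure of $\{f=0\}$ has only weighted homogeneous singularities. Then the elliptic curve $y^2=x^3+f(u,v)$ has rank at most $33588$ over $\C(u,v)$.
\end{corollary}

\begin{proof}
Take $N=6$. Over $\C(Y)$, the curve becomes the constant curve $E\colon y^2=x^3+1$, on which $\Gamma$ acts through its automorphisms of order $6$. Points over $\C(u,v)$ correspond to equivariant morphisms $Y\to E$. The only constant one is zero. So the Mordell--Weil group embeds in $\Hom_\Gamma\big(H^1(E,\Q),H^1(Y,\Q)\big)$. This space has dimension $2k$, where $k$ is the multiplicity of $e^{2\pi i/6}$ as a root of $\Delta_C$. Now apply Theorem \ref{thmA}.
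\end{proof}

\end{document}
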